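\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cp}{\mathsf{cp}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{Few-Source Extractors with Optimal Entropy and Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random function extracts from independent $n$-bit sources with error $\eps$ as soon as each source has min-entropy $O(\log(n/\eps))$. Explicit constructions match this bound when the error is constant, and when the entropy is linear in $n$. We address the whole range in between.

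First, for every $k\ge C\log n$ we construct an explicit extractor with the asymptotically optimal error $2^{-\Omega(k)}$ that uses $O(\log\log n+(\log k)^{1/3})$ sources of min-entropy $k$. In particular, $O(\log\log n)$ sources of logarithmic min-entropy suffice for polynomially small error. Second, for every constant $\eta>0$ we construct an extractor for $O(1/\eta)$ sources of min-entropy $\log^{1+\eta}(n/\eps)$. This improves a construction of Li (FOCS 2015), which needs min-entropy $\log^{2+\eta}n$ and has error $2^{-k^{\alpha}}$ for a small constant $\alpha$.

Both extractors come from a new condenser with a closed formula. It outputs the signs of sums $\sum_p\cos(2\pi z/p)$ over primes $p$, where $z$ is a sum of products of the inputs. The analysis uses Bourgain's bound for multilinear exponential sums to composite moduli in place of alternating extraction.
\end{abstract}

\section{Introduction}

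A \emph{randomness extractor} turns defective random sources into bits that are almost uniform. Two parameters govern its usefulness: how much entropy it needs, and how far its output is from uniform. The second matters most in cryptography, where the error of the extractor is added to the advantage of the adversary. This paper is about the trade-off between the two.

\begin{definition}
A random variable $X$ has \emph{min-entropy} at least $k$ if $\Pr[X=x]\le 2^{-k}$ for every $x$. If $X$ takes values in $\bits^n$, it is then called an \emph{$(n,k)$-source}.
\end{definition}

No fixed function extracts from every single $(n,k)$-source. One way around this, due to Nisan and Zuckerman \cite{NZ}, is to supply a short uniform seed.

\begin{definition}[Seeded Extractor]
A function $\Ext:\bits^n\times\bits^d\to\bits^m$ is a \emph{$(k,\eps)$-extractor} if $\Ext(X,Y)$ is $\eps$-close to uniform whenever $X$ is an $(n,k)$-source and $Y$ is uniform and independent of $X$. It is \emph{strong} if the same holds for the pair $(\Ext(X,Y),Y)$.
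\end{definition}

When no uniform bits are available, one can use several independent weak sources instead.

\begin{definition}[Independent Source Extractor]
A function $F:(\bits^n)^c\to\bits^m$ is an \emph{extractor for $c$ independent $(n,k)$-sources with error $\eps$} if $F(X_1,\dots,X_c)$ is $\eps$-close to uniform for all independent $(n,k)$-sources $X_1,\dots,X_c$.
\end{definition}

By the probabilistic method, two sources with $k=O(\log(n/\eps))$ are enough. In other words, error $2^{-\Omega(k)}$ is possible for every $k\ge C\log n$. The search for explicit constructions began with Chor and Goldreich \cite{CG}, and has succeeded at the two ends of this range.

At one end the entropy is $\delta n$ for a constant $\delta>0$. Barak, Impagliazzo and Wigderson \cite{BIW} obtained error $2^{-\Omega(n)}$ from $\poly(1/\delta)$ sources, and Li \cite{Li26} recently did so with two sources. Doron and Goodman \cite{DG} handle two sources of entropy $n^{1-\Omega(1)}$, with the larger error $2^{-n^{\Omega(1)}}$.

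At the other end the error is large. Cohen and Schulman \cite{CS} reached entropy $\log^{1+\eta}n$ with $O(1/\eta)$ sources. Chattopadhyay and Zuckerman \cite{CZ} gave a two-source extractor for polylogarithmic entropy with polynomially small error. A long series of improvements led to Li's two-source extractor for entropy $O(\log n)$ with constant error \cite{Li23}. None of these three constructions has negligible error.

Small entropy and negligible error were obtained together in a different line of work. Rao \cite{Rao} and Barak et al.\ \cite{BRSW} extract from $O(\log n/\log k)$ sources, the latter with error $2^{-k^{\Omega(1)}}$. Building on \cite{Li13a,Li13b}, Li \cite{Li15} obtained this error for three sources when $k\ge\log^{12}n$, and for $O(1/\eta)$ sources when $k\ge\log^{2+\eta}n$. These results are polynomially far from optimal in both parameters. The entropy must exceed $\log^2n$, and the error bounds proved in \cite{Li15} are weaker than $2^{-\sqrt k}$.

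\subsection{Our results}

Our first theorem matches the entropy and the error of the probabilistic method, up to constant factors in $k$ and $\log(1/\eps)$, with a slowly growing number of sources.

\begin{theorem}\label{thm:opt}
There is a constant $C$ such that for all $n\ge C$ and $C\log n\le k\le n$, there is an explicit extractor for
\[O\big(\log\log n+(\log k)^{1/3}\big)\]
independent $(n,k)$-sources, with output length $\lceil 0.9k\rceil$ and error $2^{-\Omega(k)}$.
\end{theorem}

Thus $O(\log\log n)$ sources suffice for all $k\le 2^{(\log\log n)^3}$, which includes every polylogarithmic $k$. Our second theorem uses a constant number of sources and loses an arbitrarily small power.

\begin{theorem}\label{thm:const}
Fix $0<\eta\le1$. For all sufficiently large $n$, all $0<\eps<1$ and all $k$ with
\[\log^{1+\eta}(n/\eps)\le k\le n,\]
there is an explicit extractor for $O(1/\eta)$ independent $(n,k)$-sources, with output length $\lceil0.9k\rceil$ and error $\eps$.
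\end{theorem}

In particular, a constant number of sources with entropy $\log^{1.01}n$ give negligible error. Both theorems rest on the following condenser.

\begin{theorem}\label{thm:cond}
There are integer constants $c_1,C_1\ge1$ such that for all $2\le M\le n$ there is an explicit function $\Cond:(\bits^n)^{c_1}\to\bits^M$ with the following property. For all independent $(n,k)$-sources $X_1,\dots,X_{c_1}$, every integer $1\le s\le k/(C_1\log n)$ and every $w$,
\[\Pr[\Cond(X_1,\dots,X_{c_1})=w]\le (C_1s/M)^s.\]
\end{theorem}

\begin{remark}
We do not obtain error $2^{-\Omega(k)}$ from a constant number of sources, and we prove nothing new for two sources. The constant $c_1$ is inherited from a sum-product theorem and is large.
\end{remark}

Table~\ref{tab} compares our extractors with earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Construction & Number of Sources & Min-Entropy & Error\\\hline
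\cite{BIW} & $\poly(1/\delta)$ & $\delta n$ & $2^{-\Omega(n)}$\\\hline
\cite{Li26} & 2 & $\delta n$, any constant $\delta$ & $2^{-\Omega(n)}$\\\hline
\cite{DG} & 2 & $n^{1-\Omega(1)}$ & $2^{-n^{\Omega(1)}}$\\\hline
\cite{CS} & $O(1/\eta)$ & $\log^{1+\eta}n$ & non-negligible\\\hline
\cite{CZ} & 2 & $\polylog(n)$ & $n^{-\Omega(1)}$\\\hline
\cite{Li23} & 2 & $O(\log n)$ & constant\\\hline
\cite{BRSW} & $O(\log n/\log k)$ & $k\ge\polylog(n)$ & $2^{-k^{\Omega(1)}}$\\\hline
\cite{Li15} & 3 & $k\ge\log^{12}n$ & $2^{-k^{\Omega(1)}}$\\\hline
\cite{Li15} & $\lceil14/\eta\rceil+2$ & $k\ge\log^{2+\eta}n$ & $2^{-k^{\Omega(1)}}$\\\hline
This work & $O(1/\eta)$ & $k\ge\log^{1+\eta}(n/\eps)$ & $\eps$\\\hline
This work & $O(\log\log n+(\log k)^{1/3})$ & $k\ge C\log n$ & $2^{-\Omega(k)}$\\\hline
\end{tabular}
\caption{Entropy and error of explicit extractors for independent sources.}
\label{tab}
\end{table}

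\section{Overview of the Constructions and Techniques}

This section is informal. We first explain where the earlier approach loses entropy, and then how we avoid the loss.

\subsection{A brief review of the construction in \cite{Li15}}

That construction builds a table of $\poly(n)$ rows, most of which are nearly uniform and nearly $h$-wise independent. The independence is created by alternating extraction, steered by the index of each row. A selection protocol then keeps a few rows, and these serve as seeds for a fresh source.

For error $2^{-\ell}$, every row must exchange messages of at least $\ell$ bits, so an argument about $h$ rows spends at least $h\ell$ bits of entropy. For the selection to fail with probability only $2^{-\ell}$, the parameter $h$ must also grow polynomially with $\ell$. Hence $k$ is a polynomial in $\ell$ of degree well above one.

\subsection{The new construction}

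We spend only $O(\log n)$ bits of entropy on each row, whatever the target error. A single row then has polynomially small bias at best. To compensate, we show that biases multiply across rows.

\subsubsection{Rows indexed by primes}

View the sources as integers, and take $N=\poly(n)$ primes. The row of the prime $p$ is, roughly, the phase $x_1\cdots x_r/p$ modulo $1$, for a constant $r$. A linear combination of $t$ rows is a single phase $\xi x_1\cdots x_r/q$, where $q$ is the product of the $t$ primes. By a theorem of Bourgain \cite{Bou07,Bou08}, this phase has bias $q^{-\Omega(1)}$ unless some source is concentrated modulo a divisor of $q$. The bound is exponentially small in $t$. Distinct primes thus do the work that alternating extraction did before.

A source may well be concentrated modulo some divisors. We remove such divisors one at a time, by a variant of the density-restoring partitions used in communication complexity \cite{GPW}. The phases of the removed primes are eliminated by the Cauchy--Schwarz argument of Babai, Nisan and Szegedy \cite{BNS}. This works as long as a tenth of the primes remain. Few sets of primes fail, because two distinct $n$-bit integers agree modulo at most $n$ primes. This is the counting idea behind Gallagher's larger sieve \cite{Gal}. In the end, the biases of all $t$-sets of rows add up to at most $N^{t/4}$.

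\subsubsection{From biases to a condenser}

A normalized sum of $N$ rows, raised to the power $t$, gives weight about $N^{-t/2}$ to each $t$-set. Since $1/4<1/2$, such sums have nearly the moments they would have if the rows were independent. We split the rows into $M$ groups and output the sign of each group's sum. A moment bound shows that no sign pattern is likely. Majority was applied to nearly independent rows in \cite{Vio,CS}, and low-error condensers were built from such rows in \cite{BCDT}. The difference here is that we control the biases only in total, and never identify a set of good rows.

\subsubsection{Achieving small error}

Used once, with $M=O(s)$, the condenser gives error $2^{-\Omega(k/\log n)}$. To do better we reduce the length gradually. For $M=\sqrt{nk}$ and $k\le\sqrt n$, the output still has entropy $\Omega(k)$. We use it as a weak seed to shorten fresh sources, and condense again. Rows become cheaper as the length drops, so each round can afford higher moments. This follows the iterative scheme of \cite{Rao,Li13a}, and resembles the gradually increasing independence of \cite{CRSW}.

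When the length is close to $k$, the primes still need about $\log k$ bits each, and one copy of the condenser yields too little entropy. We then run many copies on sets of sources that form a design, in the manner of Nisan and Wigderson \cite{NW}. The last rounds use an incidence theorem, as in \cite{BIW,Zuc}. These two steps account for the term $(\log k)^{1/3}$.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:sums} bounds the biases of the rows, and Section~\ref{sec:cond} proves Theorem~\ref{thm:cond}. The extractors are in Section~\ref{sec:ext}, and open problems are in Section~\ref{sec:conc}.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for $\log_2$ and $e(y)$ for $e^{2\pi iy}$. A string in $\bits^n$ is also read as an integer in $[0,2^n)$. \emph{Explicit} means computable in time $\poly(n)$, given the integer parameters. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute from now on. The field $\F_{2^m}$ can be constructed in time $\poly(m)$ \cite{Sho}.

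\subsection{Probability distributions}

Two distributions are \emph{$\eps$-close} if their probabilities differ by at most $\eps$ on every event. The collision probability of $X$ is $\cp(X)=\Pr[X=X']$, where $X'$ is an independent copy of $X$. We use three standard facts.
\begin{enumerate}
\item[(F1)] For an integer $K$, a distribution of min-entropy at least $\log K$ is a convex combination of uniform distributions on sets of size $K$.
\item[(F2)] By Markov's inequality, the values of $X$ that have probability at least $2^{-\kappa}$ carry total mass at most $2^\kappa\cp(X)$. So if $X\in\bits^m$ and $\kappa\le m$, then $X$ is $2^\kappa\cp(X)$-close to an $(m,\kappa)$-source.
\item[(F3)] If some fixed $\kappa$ coordinates of $X$ are $\eps$-close to uniform, then $X$ is $\eps$-close to a source of min-entropy $\kappa$.
\end{enumerate}

\subsection{Condensers}

\begin{definition}
A function $F:(\bits^n)^c\to\bits^M$ is a \emph{$(k\to\lambda,\eps)$-condenser} if its output on any $c$ independent $(n,k)$-sources is $\eps$-close to an $(M,\lambda)$-source.
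\end{definition}

An extractor is the special case $\lambda=M$.

\subsection{Prerequisites from previous work}

Our main tool is Bourgain's multilinear estimate for an arbitrary modulus. We need it only for sets of units.

\begin{theorem}[\cite{Bou07,Bou08}]\label{thm:bourgain}
For every $0<\gamma<1$ there are $\epsilon_0,\tau_0\in(0,1)$ and an integer $r$ such that the following holds for all sufficiently large $q$. Let $A_1,\dots,A_r\subseteq\Z_q^*$ be nonempty, and suppose that
\[|\{x\in A_j:x\equiv y\!\!\pmod d\}|<d^{-\gamma}|A_j|\]
for all $j$, all $y$ and all divisors $d$ of $q$ with $d>q^{\epsilon_0}$. Then for every $\xi\in\Z_q^*$,
\[\Big|\sum_{x_1\in A_1,\dots,x_r\in A_r}e(\xi x_1\cdots x_r/q)\Big|\le q^{-\tau_0}|A_1|\cdots|A_r|.\]
\end{theorem}

\begin{theorem}[\cite{BKT}; see \cite{Zuc} for this form]\label{thm:inc}
There is a constant $0<\alpha<1/2$ such that for every prime $p$ and every $K\le2^p$, any $K$ points and $K$ lines in $\F_{2^p}^2$ have $O(K^{3/2-\alpha})$ incidences.
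\end{theorem}

\begin{theorem}[\cite{BIW}]\label{thm:biw}
For every $\rho>0$ there are constants $c$ and $b>0$ such that, for all large $m$, there is an explicit extractor for $c$ independent $(m,\rho m)$-sources with output length at least $bm$ and error $2^{-bm}$.
\end{theorem}

\begin{theorem}[\cite{GUV}]\label{thm:guv}
There is a constant $C$ such that for all $0<\eps<1/2$ and $C\log(1/\eps)\le k\le n$, there is an explicit strong $(k,\eps)$-extractor on $n$ bits with seed length $O(\log(n/\eps))$ and output length $\lceil0.9k\rceil$.
\end{theorem}

In particular, if $d\le k$ and $d$ is at least a large constant times $\log n$, then a seed of $d$ bits gives error $2^{-\Omega(d)}$.

\section{Exponential Sums over Weak Sources}\label{sec:sums}

Fix $\delta=1/20$. Call a nonnegative measure $\nu$ on $\Z_q$ \emph{spread} if, for every divisor $d$ of $q$, every residue class modulo $d$ has measure at most $d^{-\delta}$. The case $d=1$ says that the total mass is at most $1$. We first extend Theorem~\ref{thm:bourgain} to such measures.

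\begin{lemma}\label{lem:measure}
There are constants $r$, $q_0$ and $\tau>0$ such that for every squarefree $q\ge q_0$, every $\xi\in\Z_q^*$ and all spread measures $\nu_1,\dots,\nu_r$ on $\Z_q$,
\[\Big|\int e(\xi x_1\cdots x_r/q)\,d\nu_1(x_1)\cdots d\nu_r(x_r)\Big|\le q^{-\tau}.\]
\end{lemma}

\begin{proof}
Take $\epsilon_0,\tau_0,r$ from Theorem~\ref{thm:bourgain} with $\gamma=\delta/2$, and let $\kappa=\epsilon_0\delta/2$.

Suppose first that the measures are supported on units. Write $\nu_j=\int_0^1\mathbf 1_{A_j(y)}\,dy$, where $A_j(y)=\{x:\nu_j(x)>y\}$. Let $\nu_j'$ be the part of this integral that comes from those $y$ with $y|A_j(y)|\ge q^{-\kappa}$. For such a $y$ and a divisor $d>q^{\epsilon_0}$, a class modulo $d$ contains at most
\[d^{-\delta}/y\le d^{-\delta}q^\kappa|A_j(y)|<d^{-\delta/2}|A_j(y)|\]
elements of $A_j(y)$. By Theorem~\ref{thm:bourgain}, the integral against $\nu_1',\dots,\nu_r'$ is therefore at most $q^{-\tau_0}$ in absolute value. The mass of $\nu_j-\nu_j'$ is at most
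\[\int_0^1\min(q,\,q^{-\kappa}/y)\,dy\le q^{-\kappa}(1+2\ln q).\]
So the whole integral is at most $q^{-\tau_0}+rq^{-\kappa}(1+2\ln q)$. For large $q$ this is at most $q^{-\tau_1}$, where $\tau_1>0$ is a constant.

In general, split each $\nu_j$ according to $d_j=\gcd(x_j,q)$. Fix $d_1,\dots,d_r$, let $d$ be their least common multiple, and let $q'=q/d$. Since $q$ is squarefree, $q'$ is coprime to $d$. On the corresponding pieces $d$ divides $x_1\cdots x_r$, so the integrand equals $e(\xi'x_1\cdots x_r/q')$, where $\xi'=\xi d^{-1}\in\Z_{q'}^*$. Modulo $q'$, the pieces are spread and supported on units.

If $q'\ge\sqrt q$, these pieces contribute at most $q^{-\tau_1/2}$ by the first case. Otherwise the product of their masses is at most $\prod_jd_j^{-\delta}\le d^{-\delta}\le q^{-\delta/2}$. By the divisor bound there are $q^{o(1)}$ choices of $d_1,\dots,d_r$, and the lemma follows.
\end{proof}

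The bound survives multiplication by functions that each ignore one variable.

\begin{lemma}\label{lem:cyl}
Let $q$ and $\xi$ be as in Lemma~\ref{lem:measure}. Let $\nu_1,\dots,\nu_r$ be finitely supported measures on $\Z$ that are spread modulo $q$. Let $f_1,\dots,f_r:\Z^r\to\mathbb C$ be bounded by $1$, where $f_j$ does not depend on $x_j$. Then
\[\Big|\int e(\xi x_1\cdots x_r/q)\prod_jf_j(x)\,d\nu_1\cdots d\nu_r\Big|\le q^{-\tau/2^r}.\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality $r$ times, as in \cite{BNS}. The $j$th application removes $f_j$ and replaces $x_j$ by two copies $x_j,x_j'$. Since all masses are at most $1$, the $2^r$th power of the left side is at most
\[\int e\Big(\xi\prod_j(x_j-x_j')/q\Big)\prod_jd\nu_j(x_j)\,d\nu_j(x_j').\]
The image of $\nu_j\times\nu_j$ under $(x,x')\mapsto x-x'$ is spread modulo $q$, as one sees by fixing $x'$. Now apply Lemma~\ref{lem:measure}.
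\end{proof}

We now turn to arbitrary weak sources. Let $\cP$ be the set of the $N$ smallest primes greater than $N$. For large $N$ they are all at most $N^2$. For $T\subseteq\cP$ let $q_T=\prod_{p\in T}p$. Given an integer random variable $Z$, define the \emph{bias} of $T$ by
\[\beta(T)=\max\Big|\E\,e\Big(\sum_{p\in T}h_pZ/p\Big)\Big|,\]
where the maximum is over integers $h_p$ with $p\nmid h_p$. Thus $\beta(\emptyset)=1$.

\begin{lemma}\label{lem:bias}
There are integer constants $u$ and $A\ge5$ such that the following holds for $n\ge2$ and $N\ge n^A$. Let $X_{i,j}$, for $i\in[u]$ and $j\in[r]$, be independent $(n,k)$-sources, and let $Z=\sum_{i=1}^u\prod_{j=1}^rX_{i,j}$. Then for every integer $0\le t\le k/\log N$,
\[\sum_{T\subseteq\cP,\ |T|=t}\beta(T)\le N^{t/4}.\]
\end{lemma}

\begin{proof}
Let $\sigma=\tau/(20\cdot2^r)$ and $u=\lceil1/\sigma\rceil$. Choose $A$ so large that $N\ge q_0$, all primes in $\cP$ are at most $N^2$, and
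\[N^\sigma\ge2rn,\qquad N^{1/20}\ge2^{r+2}un.\]
We may assume $t\ge1$. Note that $t\le n$. We first study a single product $X_1\cdots X_r$ and a fixed set $T$ of size $t$.

\medskip\noindent\textbf{Removing the concentrated primes.}
For $U\subseteq T$ let $m_j(x,U)=\Pr[X_j\equiv x\pmod{q_U}]$. Given a point $(x_1,\dots,x_r)$ in the support, run the following procedure. Start with $V=T$ and $U_1=\dots=U_r=\emptyset$. Look for an index $j$ and a nonempty $V'\subseteq V$ such that
\begin{equation}\label{eq:heavy}
m_j(x_j,U_j\cup V')>q_{V'}^{-\delta}\,m_j(x_j,U_j).
\end{equation}
If there are none, stop. Otherwise take the least such $j$, and for it the first such $V'$ in a fixed order. Move $V'$ from $V$ to $U_j$ and repeat. At all times,
\begin{equation}\label{eq:inv}
m_j(x_j,U_j)\ge q_{U_j}^{-\delta}\qquad\text{for every }j.
\end{equation}

The sequence of moves is the \emph{transcript}. It is determined by saying, for each prime, whether it was moved, and if so when and where. So there are at most $(rt+1)^t\le(2rn)^t$ transcripts. Each test \eqref{eq:heavy} reads only one $x_j$. Hence the points with a given transcript form a product set $E_1\times\dots\times E_r$, where $E_j$ consists of the $x_j$ that give the required outcome in all tests of source $j$, including the final ones.

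Call a transcript \emph{good} if it ends with $|V|\ge t/10$. Let $b(T)$ be the probability that the transcript is not good.

\medskip\noindent\textbf{Good transcripts.}
Fix the integers $h_p$ and a good transcript, with final sets $U_1,\dots,U_r,V$. For each $j$ fix a residue $y_j$ modulo $q_{U_j}$ of positive probability, and put
\[\nu_j(x)=\mathbf 1[x\in E_j]\cdot\Pr[X_j=x\mid X_j\equiv y_j\!\!\pmod{q_{U_j}}].\]
This measure is spread modulo $q_V$. Indeed, suppose that $V'\subseteq V$ and that a class modulo $q_{V'}$ contains a point $x$ with $\nu_j(x)>0$. The class has measure at most $m_j(x,U_j\cup V')/m_j(x,U_j)$. This is at most $q_{V'}^{-\delta}$, because the procedure stopped.

On the support of $\nu_1\times\dots\times\nu_r$ we have
\[e\Big(\sum_{p\in T}\frac{h_px_1\cdots x_r}{p}\Big)=e\Big(\frac{\xi x_1\cdots x_r}{q_V}\Big)\prod_{j=1}^r e\Big(\sum_{p\in U_j}\frac{h_p\,y_j\prod_{l\ne j}x_l}{p}\Big),\]
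where $\xi=\sum_{p\in V}h_pq_V/p$ is a unit modulo $q_V$. The $j$th factor of the product does not depend on $x_j$. Also $q_V\ge\max(q_0,N^{t/10})$. By Lemma~\ref{lem:cyl}, the integral of this function is at most $q_V^{-\tau/2^r}\le N^{-2\sigma t}$ in absolute value. Averaging over $y_1,\dots,y_r$ and summing over transcripts gives
\begin{equation}\label{eq:one}
\Big|\E\,e\Big(\sum_{p\in T}h_pX_1\cdots X_r/p\Big)\Big|\le(2rn)^tN^{-2\sigma t}+b(T)\le N^{-\sigma t}+b(T).
\end{equation}

\medskip\noindent\textbf{The other transcripts.}
By \eqref{eq:inv}, (F2) and independence, the procedure ends with given sets $U_1,\dots,U_r$ with probability at most
\[\prod_jq_{U_j}^\delta\,\cp(X_j\bmod q_{U_j})\le N^{t/10}\prod_j\cp(X_j\bmod q_{U_j}).\]
Two distinct $n$-bit integers are congruent modulo at most $n$ primes, and two independent copies of $X_j$ are equal with probability at most $2^{-k}$. Hence for $1\le v\le t$,
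\[\sum_{U\subseteq\cP,\ |U|=v}\cp(X_j\bmod q_U)\le n^v+2^{-k}N^v\le(2n)^v.\]
The bound $(2n)^v$ also holds for $v=0$.

To sum $b(T)$ over all $T$, first choose the sizes of $U_1,\dots,U_r$, in at most $(t+1)^r\le2^{rt}$ ways. This fixes $|V|<t/10$, so there are at most $N^{t/10}$ choices of $V$. Then sum over the sets $U_j$. We get
\begin{equation}\label{eq:bad}
\sum_{|T|=t}b(T)\le2^{rt}\cdot N^{t/10}\cdot N^{t/10}(2n)^t=(2^{r+1}n)^tN^{t/5}.
\end{equation}

\medskip\noindent\textbf{Adding the $u$ products.}
Let $b_i(T)$ be the quantity $b(T)$ for the $i$th product. It does not depend on the $h_p$. The products are independent, so \eqref{eq:one} gives
\[\beta(T)\le\prod_{i=1}^u\min\big(1,\,N^{-\sigma t}+b_i(T)\big)\le N^{-t}+\sum_{i=1}^ub_i(T).\]
By \eqref{eq:bad}, the sum over $T$ is at most $1+u(2^{r+1}n)^tN^{t/5}\le(2^{r+2}un)^tN^{t/5}\le N^{t/4}$.
\end{proof}

\section{The Condenser}\label{sec:cond}

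Let $c_1=ur$. In this section we write the output bits as $\pm1$.

\begin{algorithm}[$\Cond$]\mbox{}\\
\textbf{Input:} integers $x_{i,j}\in[0,2^n)$ for $i\in[u]$, $j\in[r]$.\\
\textbf{Output:} $M$ bits, where $2\le M\le n$.\\
\textbf{Parameters:} $B=n^A$ and $N=MB$. Split $\cP$ into consecutive groups $\cP_1,\dots,\cP_M$ of $B$ primes each.
\begin{enumerate}
\item Compute the integer $z=\sum_{i=1}^u\prod_{j=1}^rx_{i,j}$.
\item For each $g\in[M]$, compute a rational number within $1/4$ of $\sqrt{2/B}\sum_{p\in\cP_g}\cos(2\pi z/p)$.
\item Let the $g$th output bit be $+1$ if this number is nonnegative, and $-1$ otherwise.
\end{enumerate}
\end{algorithm}

All primes involved are at most $\poly(n)$, so the algorithm runs in polynomial time. Its analysis uses an elementary symmetric polynomial, as in the tail bounds of \cite{SSS}.

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
We may assume $s\le M$. We will take $C_1\ge6(A+1)$, so that Lemma~\ref{lem:bias} applies to all $t\le6s$. Fix $w\in\{\pm1\}^M$. Define trigonometric polynomials in real variables $(\theta_p)_{p\in\cP}$ by
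\[S_g=\frac1{\sqrt{2B}}\sum_{p\in\cP_g}\big(e(\theta_p)+e(-\theta_p)\big),\qquad R_g=R(w_gS_g),\qquad Q=\sum_{I\subseteq[M],\ |I|=s}\ \prod_{g\in I}R_g,\]
where
\[R(y)=2+y(y-1)^2=2+y-2y^2+y^3.\]
These are real valued. Expectations below are taken at the random point $\theta_p=Z/p$.

If the output is $w$, then $w_gS_g\ge-1/4$ for every $g$. Since $R(y)\ge1$ for $y\ge-1/4$, we then have $Q\ge\binom Ms$. Therefore
\begin{equation}\label{eq:markov}
\Pr[\Cond=w]\le\E[Q^2]\Big/\binom Ms^2.
\end{equation}

For a trigonometric polynomial $G=\sum_h\widehat G(h)\,e(\sum_ph_p\theta_p)$, let $\|G\|_T$ be the sum of $|\widehat G(h)|$ over the integer vectors $h$ whose support is exactly $T$.

Expand $S_g^d$, for $1\le d\le6$, into $(2B)^d$ terms. In a term with support $T$, every prime of $T$ occurs at least once, and any other prime that occurs does so at least twice. So at most $(d-|T|)/2$ other primes occur, and there are at most $(2d)^dB^{(d-|T|)/2}$ such terms. Each has coefficient $(2B)^{-d/2}$. Hence there is a constant $C_0\ge1$ such that for all $T$,
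\[\|R_g\|_T\le C_0B^{-|T|/2}\qquad\text{and}\qquad\|R_g^2\|_T\le C_0B^{-|T|/2}.\]
The constant terms of $S_g$, $S_g^2$ and $S_g^3$ are $0$, $1$ and $0$. So $R_g$ has constant term $0$.

For $s$-sets $I,J\subseteq[M]$, let
\[G_{I,J}=\prod_{g\in I\cap J}R_g^2\prod_{g\in I\triangle J}R_g,\]
so that $Q^2=\sum_{I,J}G_{I,J}$. The factors involve disjoint sets of variables, so $\|G_{I,J}\|_T\le C_0^{2s}B^{-|T|/2}$. Moreover $\|G_{I,J}\|_T=0$ unless $|T|\le6s$ and $T$ meets $\cP_g$ for every $g\in I\triangle J$.

Every nonzero frequency $h_p$ in $G_{I,J}$ satisfies $|h_p|\le6<p$. Also $N^{1/4}B^{-1/2}=(M/B)^{1/4}\le1/M$, because $A\ge5$. Lemma~\ref{lem:bias} now gives
\[|\E\,G_{I,J}|\le\sum_T\|G_{I,J}\|_T\,\beta(T)\le C_0^{2s}\sum_{t\ge|I\triangle J|}M^{-t}\le2C_0^{2s}M^{-|I\triangle J|}.\]
For each $I$ we have $\sum_JM^{-|I\triangle J|}\le(1+1/M)^M\le3$. Thus $\E[Q^2]\le6C_0^{2s}\binom Ms$. By \eqref{eq:markov} and $\binom Ms\ge(M/s)^s$,
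\[\Pr[\Cond=w]\le(6C_0^2s/M)^s.\]
Any integer $C_1\ge\max(6C_0^2,\,6(A+1))$ completes the proof.
\end{proof}

\section{The Extractor}\label{sec:ext}

Throughout this section $n\ge C$ and $C\log n\le k\le n$, where $C$ is a sufficiently large constant.

\subsection{Shortening fresh sources}

Composing condensers in a tree would multiply the number of sources in each round. We avoid this by letting one weak seed shorten many fresh sources.

\begin{definition}
A function $\Sh:\bits^n\times\bits^M\to\bits^{n'}$ is a \emph{$(\lambda,\eps)$-shortener} if the following holds for every $(n,k)$-source $X$ and every $(M,\lambda)$-source $W$. The distance from $\Sh(X,w)$ to the nearest $(n',k/3)$-source, averaged over $w\leftarrow W$, is at most $\eps$.
\end{definition}

\begin{lemma}\label{lem:compose}
Let $F:(\bits^n)^c\to\bits^M$ be a $(k\to\lambda,\eps)$-condenser, let $\Sh$ be a $(\lambda,\eps_1)$-shortener, and let $G:(\bits^{n'})^{c'}\to\bits^{M'}$ be a $(k/3\to\lambda',\eps_2)$-condenser. Then
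\[F'(y,x_1,\dots,x_{c'})=G\big(\Sh(x_1,F(y)),\dots,\Sh(x_{c'},F(y))\big)\]
is a $(k\to\lambda',\ \eps+c'\eps_1+\eps_2)$-condenser for $c+c'$ sources.
\end{lemma}

\begin{proof}
At a cost of $\eps$, replace $F(Y)$ by an $(M,\lambda)$-source $W$ independent of the $X_i$. Given $W=w$, the variables $\Sh(X_i,w)$ are independent. Let $d_i(w)$ be their distances from $(n',k/3)$-sources. The output is then within $\eps_2+\sum_id_i(w)$ of an $(M',\lambda')$-source. Now average over $w$, and note that a mixture of $(M',\lambda')$-sources is again such a source.
\end{proof}

We use two shorteners. The first is polynomial hashing. The second is the sampling step of \cite{Li15}, which has a longer output but needs less entropy in the seed.

\begin{lemma}\label{lem:short}
Let $k\le M\le n^4$. There are explicit shorteners with the following parameters.
\begin{enumerate}
\item[(a)] A $(k,2^{-k/3})$-shortener with $n'=M$.
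\item[(b)] A $(\lambda,2^{-\Omega(\lambda)})$-shortener with $n'=M^a$, whenever $C_2\log n\le\lambda\le k$. Here $a\ge2$ and $C_2$ are integer constants.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Read $x$ as a polynomial over $\F_2$ of degree less than $n$, and evaluate it at $w\in\F_{2^M}$. Distinct polynomials agree at no more than $n-1$ points. So
\[\E_{w\leftarrow W}\,\cp(\Sh(X,w))\le2^{-k}+(n-1)2^{-k}\le2^{-2k/3},\]
and (F2) applies with $\kappa=k/3$.

(b) Let $d=\lfloor\lambda/4\rfloor$. By Theorem~\ref{thm:guv}, there is a $(\lfloor\lambda/2\rfloor,1/4)$-extractor $\Ext_1$ from $M$ bits to $d$ bits with seed length $O(\log M)$. There is also a strong $(k,\zeta^2)$-extractor $\Ext_2$ from $n$ bits to $\lceil0.9k\rceil$ bits with seed length $d$, where $\zeta=2^{-\Omega(\lambda)}<1/2$. Let $\Sh(x,w)$ be the concatenation of $\Ext_2(x,\Ext_1(w,i))$ over all seeds $i$. Its length is $k\cdot\poly(M)$, and we pad it to $M^a$.

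Call $y\in\bits^d$ bad if $\Ext_2(X,y)$ is not $\zeta$-close to uniform. At most a $\zeta$ fraction of the strings $y$ are bad. Consider the set of $w$ for which $\Ext_1(w,i)$ is bad for every $i$. It has fewer than $2^{\lambda/2}$ elements, since otherwise $\Ext_1$ would fail on the uniform distribution over it. So with probability at least $1-2^{-\lambda/2}$ over $W$, some block of $\Sh(X,w)$ is $\zeta$-close to uniform. Now apply (F3).
\end{proof}

\subsection{A constant number of sources}

We prove a trade-off between the number of sources and the error.

\begin{theorem}\label{thm:trade}
For every integer $H$ with $\log k\le H\le k/(C\log n)$, there is an explicit extractor for $O(1+\log\log n/\log H)$ independent $(n,k)$-sources, with output length $\lceil0.9k\rceil$ and error $2^{-\Omega(k/H)}$.
\end{theorem}

\begin{algorithm}\label{alg:trade}\mbox{}\\
\textbf{Parameters:} $\lambda=\lfloor k/(9aC_1H)\rfloor$, $L=\lceil\log\log n/\log H\rceil$, $M_0=n$ and $M_{j+1}=\lceil kM_j^{1/H}\rceil$. All shortening uses Lemma~\ref{lem:short}(b).
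\begin{enumerate}
\item Let $W_0$ be the first source.
\item For $j=0,\dots,L-1$, shorten $c_1$ fresh sources with the seed $W_j$. Apply $\Cond$ with output length $M_{j+1}$ to obtain $W_{j+1}$.
\item Shorten a constant number of fresh sources with the seed $W_L$. Apply $\Cond$ with output length $2C_1\lambda$ to disjoint groups of them. Feed the results to the extractor of Theorem~\ref{thm:biw} with $\rho=1/(2C_1)$, and call its output $V$.
\item Output $\Ext(X,V)$, where $X$ is a fresh source and $\Ext$ is from Theorem~\ref{thm:guv}.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:trade}]
For large $C$ we have $H\ge2$, and $\lambda/\log n$ exceeds any constant we need. From $\log M_{j+1}\le\log(2k)+(\log M_j)/H$ we get
\[\log M_j\le2\log(2k)+H^{-j}\log n.\]
Thus $k\le M_j\le n^4$ for all $j$, and $M_L\le8k^2\le k^3$.

In round $j$ of step 2, the condenser has inputs of length $M_j^a\ge M_{j+1}$. Apply Theorem~\ref{thm:cond} with entropy $k/3$ and
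\[s=\Big\lfloor\frac{k}{3aC_1\log M_j}\Big\rfloor\ge\frac{k}{6aC_1\log M_j}.\]
Since $C_1s\le k$, the output has min-entropy at least
\[s\log\frac{M_{j+1}}{C_1s}\ge\frac{s\log M_j}{H}\ge\lambda.\]
By Lemma~\ref{lem:compose} and induction, $W_j$ is within $jc_12^{-\Omega(\lambda)}$ of an $(M_j,\lambda)$-source.

In step 3 the inputs of $\Cond$ have length $n'=M_L^a$, and $\log n'\le3a\log k\le3aH$. So Theorem~\ref{thm:cond} applies with entropy $k/3$ and $s=\lambda$, and gives outputs of min-entropy $\lambda$. Their entropy rate is $1/(2C_1)$. By Theorem~\ref{thm:biw} and Lemma~\ref{lem:compose}, $V$ has $\Omega(\lambda)$ bits and is within $O(L)\cdot2^{-\Omega(\lambda)}$ of uniform. We may truncate it to at most $k$ bits.

Step 4 adds error $2^{-\Omega(\lambda)}$. Since $L\le\log n\le\lambda$, the total error is $2^{-\Omega(k/H)}$. The number of sources is $O(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
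Take $H=\lceil k^{\eta/3}\rceil$. Since $(1+\eta)(1-\eta/3)\ge1+\eta/3$, we have
\[k/H\ge\tfrac12\log^{1+\eta/3}(n/\eps).\]
For large $n$, Theorem~\ref{thm:trade} therefore applies and gives error at most $\eps$. As $\log H\ge(\eta/3)\log\log n$, it uses $O(1/\eta)$ sources.
\end{proof}

\subsection{Optimal error}

To reach error $2^{-\Omega(k)}$ we keep entropy $k$ in every seed. We measure progress by the ratio $\Delta=M/k$, where $M$ is the length of the seed. The next two lemmas reduce this ratio. In both, $\Delta_0$ is a sufficiently large constant and $\Delta_0k\le M\le n$.

\begin{lemma}\label{lem:sqrt}
There is an explicit $(k/3\to k,0)$-condenser for $O\big(\sqrt{\log M/\log\Delta}\,\big)$ sources of length $M$, with output length at most $k\sqrt\Delta$.
\end{lemma}

\begin{proof}
Let $s=\lfloor k/(6C_1\log M)\rfloor\ge k/(12C_1\log M)$. Take $\Cond$ with output length $\lceil C_1s\sqrt\Delta\rceil\le M$. By Theorem~\ref{thm:cond}, on independent $(M,k/6)$-sources each output has probability at most $\vartheta=\Delta^{-s/2}\le1/2$. Let
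\[D=\Big\lceil\frac{k}{s\log\Delta}\Big\rceil\le\frac{2k}{s\log\Delta}=O\Big(\frac{\log M}{\log\Delta}\Big),\]
so that $\vartheta^D\le2^{-k/2}$.

Let $p$ be the least prime that is at least $\max(c_1,\sqrt D)$. Index $c_1p=O(\sqrt D)$ sources by $[c_1]\times\F_p$. A \emph{line} is a set $\{(j,y+jy'):j\in[c_1]\}$ with $y,y'\in\F_p$. Lines given by different pairs $(y,y')$ share at most one source. Apply $\Cond$ to each of $D$ such lines and concatenate the outputs.

Fix a value of the concatenation, and let $\mathcal E_i$ be the event that the first $i$ outputs agree with it. Fix all sources outside the $i$th line. Each earlier output now depends on at most one of the $c_1$ remaining sources, so $\mathcal E_{i-1}$ is a product set. If this set has probability at least $2^{-k/6}$, then conditioning on it leaves independent $(M,k/6)$-sources. Averaging over the fixed sources, we get
\[\Pr[\mathcal E_i]\le\vartheta\Pr[\mathcal E_{i-1}]+2^{-k/6}.\]
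Hence $\Pr[\mathcal E_D]\le\vartheta^D+2\cdot2^{-k/6}\le2^{-k/7}$.

Seven copies of this construction, on disjoint sources, give min-entropy $k$. Their total length is at most
\[7D\cdot2C_1s\sqrt\Delta\le\frac{28C_1}{\log\Delta}\,k\sqrt\Delta\le k\sqrt\Delta.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:half}
There is an explicit $(k/3\to k,0)$-condenser for $O(1)$ sources of length $M$, with output length at most $M/2$.
\end{lemma}

\begin{proof}
Consider two independent $(m,\kappa)$-sources, where $\kappa\le m/2$ and $\kappa$ is large. Let $p$ be the least prime that is at least $m/2$. After padding, read the inputs as $(x_1,x_2)$ and $(y_1,y_2)$ in $\F_{2^p}^2$, and output $x_1y_1+x_2+y_2$.

For a fixed output value, each $(y_1,y_2)$ determines a different line on which $(x_1,x_2)$ must lie. By (F1) and Theorem~\ref{thm:inc}, the output has min-entropy at least $(1/2+\alpha)\kappa-O(1)\ge(1+\alpha)\kappa/2$. By the prime number theorem, its length $p$ is at most $(1+\alpha/2)m/2$.

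Choose a constant $d$ with $\big(\frac{1+\alpha}{1+\alpha/2}\big)^d\ge12$, and apply this step along a binary tree with $2^d$ leaves. The conditions on $\kappa$ hold at every level if $\Delta_0\ge2^d$ and $k$ is large. The root has min-entropy at least $\kappa_d=\big(\frac{1+\alpha}2\big)^dk/3$, and its length is at most $\kappa_dM/(4k)$. Now concatenate $\lceil k/\kappa_d\rceil\le2k/\kappa_d$ independent copies.
\end{proof}

\begin{algorithm}\label{alg:opt}\mbox{}\\
The algorithm maintains a seed $W$ of length $\Delta k$. To \emph{update $W$ by $G$} means to shorten fresh sources with the seed $W$ as in Lemma~\ref{lem:short}(a), apply $G$ to them, and let the result be the new $W$.
\begin{enumerate}
\item Let $W$ be the first source.
\item While $\Delta\ge\max\big(\Delta_0,2^{(\log k)^{1/3}}\big)$, update $W$ by the condenser of Lemma~\ref{lem:sqrt}.
\item While $\Delta\ge\Delta_0$, update $W$ by the condenser of Lemma~\ref{lem:half}.
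\item Update $W$ by the extractor of Theorem~\ref{thm:biw} with $\rho=1/(3\Delta_0)$, and keep at most $k$ bits.
\item Output $\Ext(X,W)$, where $X$ is a fresh source and $\Ext$ is from Theorem~\ref{thm:guv}.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
We first count the sources. Each round of step 2 at least halves $\log\Delta$, so there are $O(\log\log n)$ rounds. A round uses $O\big(1+\sqrt{\log k/\log\Delta}\,\big)$ sources. The square roots grow by a factor of at least $\sqrt2$ from one round to the next, and the last is at most $(\log k)^{1/3}$. So they sum to $O((\log k)^{1/3})$. Step 3 has at most $(\log k)^{1/3}+1$ rounds, each with $O(1)$ sources. The total is
\[c=O\big(\log\log n+(\log k)^{1/3}\big).\]

By Lemmas~\ref{lem:compose} and~\ref{lem:short}(a), throughout steps 2 and 3 the seed is within $c2^{-k/3}$ of a source of min-entropy $k$. In step 4 the shortened sources have length between $k$ and $\Delta_0k$, so entropy $k/3$ means rate at least $\rho$. Hence step 4 produces $\Omega(k)$ bits that are within $c2^{-k/3}+2^{-\Omega(k)}$ of uniform. Since $k\ge C\log n$, this seed is long enough for step 5, which adds error $2^{-\Omega(k)}$. Finally $c=O(k)$, so the total error is $2^{-\Omega(k)}$. Every step takes time $\poly(n)$.
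\end{proof}

\section{Conclusions and Open Problems}\label{sec:conc}

We have shown that entropy $O(\log(n/\eps))$ can be achieved explicitly with few sources, and entropy $\log^{1+\eta}(n/\eps)$ with a constant number of them. The main question left open is whether a constant number of sources, and ideally two, suffice for entropy $O(\log(n/\eps))$. We do not know this even for $\eps=1/n$.

A more modest goal is to remove the term $(\log k)^{1/3}$ from Theorem~\ref{thm:opt}. It arises because most of $t$ distinct primes need about $\log t$ bits each. It would also be interesting to prove a version of Lemma~\ref{lem:bias} for two sources, which would make the number of sources in Theorem~\ref{thm:const} small and explicit.

\end{document}
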